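\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\G{\Gamma}
\def\a{\alpha}
\def\b{\beta}
\def\sm{\setminus}
\def\ng{\mathcal{N}(\Gamma)}
\def\OO{\mathcal{O}}
\def\FF{\mathcal{F}}
\def\scra{\mathcal{A}}
\def\scrc{\mathcal{C}}
\def\wt{\widetilde}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{$L^2$--Betti numbers and rational curves on algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F35; Secondary 14J29, 32Q30, 58J22}
\keywords{$L^2$--Betti numbers, rational curves, fundamental groups, curve complements}

\begin{abstract}
Lang's conjecture predicts that a surface of general type contains only finitely many
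rational curves. We prove this for every complex projective surface with infinite
fundamental group, with no further hypothesis on the group. It follows from a general
inequality: for an infinite Galois cover of a quasi--projective surface, for instance of a
plane curve complement, either the curves with finite monodromy move in a family, or their
weighted number is at most the second $L^2$--Betti number. We also prove the finiteness
theorem in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a smooth connected complex quasi--projective surface and let
$\a:\pi_1(U)\to\G$ be an epimorphism. We write $b_p^{(2)}(U,\a)$ for the associated
$L^2$--Betti numbers, which are recalled in Section \ref{section:l2}. By a \emph{curve} in
$U$ we mean a closed irreducible algebraic curve. Given a curve $A$ with normalization
$A^\nu$, we denote by $\G_A$ the image of $\pi_1(A^\nu)$ in $\G$. This subgroup is
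defined up to conjugacy, and we say that $A$ has \emph{finite monodromy} if it is finite.
A curve is \emph{rational} if $A^\nu\cong\P^1$. It may have arbitrary singularities.

Friedl, Leidy and Maxim \cite{FLM09} showed that if $U$ is the complement of a plane curve
in general position at infinity, and if the total linking homomorphism factors through $\a$,
then $b_2^{(2)}(U,\a)=\chi(U)$ and the other $L^2$--Betti numbers vanish. Their aim, which goes
back to Zariski, was to relate the fundamental group to the geometry of curves. We will show
that on any surface the second $L^2$--Betti number bounds the number of curves with finite
monodromy. We begin with the main application.

\begin{theorem}\label{thm:rational}
Let $X$ be a smooth complex projective surface with infinite fundamental group. Then one of
the following holds.
\begin{enumerate}
\item $X$ contains at most $10\chi(\OO_X)-K_X^2$ rational curves.
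\item There is a morphism with connected fibers from $X$ onto a curve such that the
fundamental group of a general fiber has finite image in $\pi_1(X)$, and every rational
curve lies in a fiber.
\end{enumerate}
In particular, either $X$ is birationally ruled or it contains only finitely many rational
curves.
\end{theorem}

The bound is attained by the blow--up of an abelian surface in any number of distinct points.
The hypothesis on $\pi_1(X)$ cannot be dropped, as elliptic K3 surfaces with infinitely many
sections show.

Lang conjectured that a surface of general type contains only finitely many rational or
elliptic curves. Bogomolov \cite{Bo77} proved this when $c_1^2>c_2$, and Miyaoka
\cite{Mi08} made that case effective and also treated smooth curves. If the universal cover of
$X$ is holomorphically convex and non--compact, then the finiteness statement in Theorem
\ref{thm:rational} follows at once from the existence of the Shafarevich morphism (cf.
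\cite{Ko95}). By \cite{EKPR12} this applies when $\pi_1(X)$ is linear over $\C$. But
holomorphic convexity can fail for surfaces \cite{Op26}, and $\pi_1(X)$ can be infinite
without having any non--trivial finite quotient or linear representation \cite{HW26}. We know
of no earlier finiteness theorem for rational curves which assumes only that $\pi_1(X)$ is
infinite.

The general inequality is the following. Degrees are taken with respect to a fixed projective
embedding of $U$.

\begin{theorem}\label{thm:main}
Let $U$ be a smooth connected complex quasi--projective surface and let
$\a:\pi_1(U)\to\G$ be an epimorphism onto an infinite group. Then exactly one of the
following holds.
\begin{enumerate}
\item Summing over all curves $A\subset U$ with finite monodromy, we have
\[ \sum_A\frac{1}{|\G_A|}\leq b_2^{(2)}(U,\a).\]
\item There are uncountably many curves with finite monodromy, and their degrees are bounded.
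\end{enumerate}
\end{theorem}

In the situation of \cite[Theorem~1.1]{FLM09} the right hand side is $\chi(U)$. If the
finite subgroups of $\G$ have bounded order, then in case (1) the union of the curves with
finite monodromy is a proper algebraic subset. A priori it is only a countable union of curves.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $U$ be a smooth complex quasi--projective surface of non--negative logarithmic
Kodaira dimension with $\pi_1(U)$ infinite. Then only finitely many curves in $U$ have
normalization $\P^1$ or $\C$. In particular, if $U=\P^2\sm\scrc$, then only finitely many
rational curves meet $\scrc$ in exactly one place.
\item A smooth complex projective variety of dimension at least two which has infinite
fundamental group and is not uniruled contains only finitely many rationally connected prime
divisors.
\end{enumerate}
\end{corollary}

Our last result holds over any algebraically closed field.

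\begin{theorem}\label{thm:charp}
A smooth projective surface which has infinite \'etale fundamental group and is not uniruled
contains only finitely many rational curves.
\end{theorem}

The proofs use the intersection matrix of the compact curves in the cover. This matrix is
negative semi--definite. That fact is due to Nori \cite{No83}; see also Campana \cite{Ca98}
and Napier--Ramachandran \cite{NR98}. We include a proof, since we need the case of equality.
The compact curves may form infinite connected configurations, and these cannot be contracted.
The main observation of this paper is that, outside the fibered case, the matrix is
nevertheless injective on $\ell^2$. Every curve with finite monodromy therefore uses up its own
share of the $L^2$--cohomology, whatever its degree and however often it meets the others.

\section{$L^2$--Betti numbers}\label{section:l2}

\subsection{Definitions and residues}

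Let $\ng$ be the von Neumann algebra of a countable group $\G$. We view it as a left
$\G$--module and as a right $\ng$--module. There is an embedding of left $\G$--modules
$\ng\subset\ell^2(\G)$, where $(gb)(x)=b(g^{-1}x)$. If $Y$ has the homotopy type of a finite
complex and $\a:\pi_1(Y)\to\G$ is a homomorphism, then $\ng$ defines a local system on $Y$ and
\[ b_p^{(2)}(Y,\a)=\dim_{\ng}H^p(Y;\ng)<\infty.\]
The dimension is additive in short exact sequences. We refer to \cite[Chapters~1 and~6]{Lu02}
for these facts. If $H\subset\G$ is finite, then the module of invariants $\ng^H$ has
dimension $1/|H|$. If $H$ is infinite, then $\ell^2(\G)^H=0$.

Let $Y$ be a complex surface, let $\mathcal{M}$ be a local system on $Y$, and let
$E=\bigcup E_j$ be a closed reduced analytic curve with irreducible components $E_j$. We
denote by $E_j^\circ$ the complement in $E_j$ of the singular points of $E$. Removing a
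discrete set from $Y$ does not change $H^2$, so the Gysin sequence takes the form
\begin{equation}\label{eq:gysin}
H^1(Y\sm E;\mathcal{M})\xrightarrow{\ \mathrm{res}\ }\prod_jH^0(E_j^\circ;\mathcal{M})
\longrightarrow H^2(Y;\mathcal{M}).
\end{equation}
The residue along $E_j$ of a crossed homomorphism is its value on a meridian of $E_j$. For
$\mathcal{M}=\C$ the second map sends $(r_j)$ to the class of the locally finite divisor
$\sum r_jE_j$.

\subsection{A Perron--Frobenius lemma}

Let a group $G$ act on a set $\FF$ with finitely many orbits. By an \emph{intersection matrix}
we mean a symmetric $G$--invariant integer matrix $M$ indexed by $\FF$ which has finitely many
non--zero entries in each row and non--negative entries off the diagonal. It defines a bounded
self--adjoint operator on $\ell^2(\FF)$, and for every $r\in\ell^2(\FF)$ we have
\begin{equation}\label{eq:abs}
\langle Mr,r\rangle\leq\langle M|r|,|r|\rangle.
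\end{equation}

\begin{lemma}\label{lem:pf}
If an intersection matrix $M$ is negative definite on finitely supported vectors, then it is
injective on $\ell^2(\FF)$.
\end{lemma}

This is the usual Perron--Frobenius argument. A related statement for finite graphs is the
bound on the multiplicity of the second eigenvalue in \cite{JTYZZ21}.

\begin{proof}
Join two distinct elements of $\FF$ by an edge if the corresponding entry of $M$ is positive.
The operator $M$ is the direct sum of its restrictions to the components of this graph, and it
is injective on the finite components. Let $\FF_0$ be an infinite component, and suppose that
$Mr=0$ for some non--zero $r\in\ell^2(\FF_0)$.

By continuity $M\leq0$, so \eqref{eq:abs} gives $M|r|=0$. If $|r|$ vanishes at a vertex, then
this equation forces it to vanish at all neighbors. Hence $r$ vanishes nowhere on $\FF_0$. As
this applies to every non--zero element of the kernel, the kernel on $\FF_0$ is
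one--dimensional. It contains a unique positive unit vector $s$, which must be invariant under
the stabilizer $G_0$ of $\FF_0$.

An element of $G$ which maps one vertex of $\FF_0$ to another lies in $G_0$. Thus $G_0$ has
finitely many orbits on $\FF_0$, and one of them is infinite. The vector $s$ is a positive
constant on this orbit, which contradicts $s\in\ell^2$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Compact curves in infinite covers}

We first record a criterion for the existence of a fibration. The argument is that of Totaro
\cite[Theorem~2.1]{To00}, and it works over any algebraically closed field.

\begin{lemma}\label{lem:three}
Let $F_1,F_2,F_3$ be non--zero effective nef divisors with pairwise disjoint supports on a
smooth projective surface $X$. Then there is a morphism with connected fibers from $X$ onto a
smooth curve whose fibers are numerically proportional to each $F_i$.
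\end{lemma}

\begin{proof}
By the Hodge index theorem the $F_i$ have square zero and are numerically proportional. After
replacing them by multiples we can assume that $L=\OO(F_1-F_2)$ lies in the abelian variety
$P=\Pic^0(X)_{\mathrm{red}}$. Let $C_j$ be the normalizations of the components of $F_3$. Then
$L$ lies in the kernel of $P\to\prod_j\Pic^0(C_j)$.

If this kernel is finite, then $mF_1$ and $mF_2$ are linearly equivalent for some $m>0$, and
they span a pencil without base points. Otherwise the kernel contains a non--zero abelian
subvariety $P_0$. The map $X\to\operatorname{Alb}(X)\to P_0^\vee$ is then non--constant and
contracts every $C_j$. The pull--back $H$ of an ample divisor is nef, is not numerically
trivial, and satisfies $H\cdot F_3=0$. So $H$ is proportional to $F_3$ and $H^2=0$, which
means that the image is a curve. In both cases we take the Stein factorization.
\end{proof}

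The next lemma is a form of the Hodge index theorem for non--compact surfaces. Pluriharmonic
functions of finite energy are used in a similar way in \cite{Gr89} and \cite{NR95}.

\begin{lemma}\label{lem:index}
Let $(Y,\omega)$ be a connected complete K\"ahler surface. Let $F$ and $F'$ be non--zero
effective divisors with disjoint compact supports such that $\int_F\omega=\int_{F'}\omega$.
Then $F^2+F'^2\leq0$. If equality holds, then there is a non--constant pluriharmonic function
on $Y\sm(F\cup F')$.
\end{lemma}

\begin{proof}
Give $\OO(F-F')$ a smooth hermitian metric for which the canonical meromorphic section $s$ has
norm one outside a compact set. The Chern form $\theta$ has compact support, and
\[ \int\theta\wedge\omega=0,\qquad\int\theta\wedge\theta=F^2+F'^2.\]
We normalize $d^c$ so that $\theta=-dd^c\log|s|$ away from $F\cup F'$.

Apply the Poincar\'e inequality on a connected, relatively compact, smooth domain containing
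the support of $\theta$. Since $\int\theta\wedge\omega=0$, it gives
\[ \Big|\int\varphi\,\theta\wedge\omega\Big|\leq C\|d\varphi\|_{L^2}
\qquad\mbox{for all }\varphi\in C_c^\infty(Y).\]
We apply the Riesz representation theorem in the $L^2$--closure of $dC_c^\infty(Y)$. By the
local Poincar\'e inequality every element of this closure is exact. Together with elliptic
regularity this yields a smooth real function $u$ with
\[ du\in L^2,\qquad dd^cu\wedge\omega=\theta\wedge\omega.\]

The form $\Delta du=d\Delta u$ has compact support. The Laplacian commutes with the complex
structure, so $d^cu$ and $\Delta d^cu$ both lie in $L^2$. As $Y$ is complete, it follows that
$dd^cu\in L^2$. The real $(1,1)$--form $\sigma=\theta-dd^cu$ is primitive, hence
anti--self--dual. The form $d^cu\wedge(2\theta-dd^cu)$ and its differential are integrable, so
Gaffney's version of Stokes' theorem \cite{Ga54} gives
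\[ F^2+F'^2=\int\theta\wedge\theta=\int\sigma\wedge\sigma=-\|\sigma\|_{L^2}^2\leq0.\]
If equality holds, then $\sigma=0$ and $u+\log|s|$ is pluriharmonic on $Y\sm(F\cup F')$. It is
unbounded near $F$, so it is not constant.
\end{proof}

\begin{proposition}\label{prop:dich}
Let $X$ be a smooth complex projective surface, let $V\subset X$ be the complement of a
possibly empty normal crossing divisor, and let $p:\wt V\to V$ be a connected Galois cover with
infinite group $\G$. Then one of the following holds.
\begin{enumerate}
\item The intersection form is negative definite on the real divisors with compact support in
$\wt V$.
\item There is a morphism $f:X\to B$ with connected fibers onto a smooth curve such that a
general fiber lies in $V$ and has finite monodromy. Moreover every curve in $V$ with finite
monodromy lies in a fiber.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a complete K\"ahler metric on $V$, for example one of Poincar\'e type, and lift it to
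$\wt V$. Since $\G$ is infinite and acts properly, every compact subset of $\wt V$ has
arbitrarily many pairwise disjoint translates. Applying Lemma \ref{lem:index} to a compact
effective divisor $F$ and a disjoint translate, we get $F^2\leq0$. By \eqref{eq:abs} the
intersection form on compact divisors is negative semi--definite. In particular a compact
divisor of square zero is orthogonal to all compact curves.

Suppose that the form is not definite. Its matrix is integral, so there is a non--zero
integral compact divisor of square zero. Using \eqref{eq:abs} and passing to a connected
component, we get a non--zero effective divisor $F$ with connected compact support and $F^2=0$.
Choose $g,g'\in\G$ such that $F$, $gF$ and $g'F$ are pairwise disjoint. Lemma \ref{lem:index},
applied to $gF$ and $g'F$, gives a function $h$ which is pluriharmonic near $F$. By analytic
continuation it is not constant on any open set. By the maximum principle it is constant on
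$F$, and we can assume that it vanishes there.

Let $N$ be a neighborhood of $F$ which deformation retracts to $F$ and on which $h$ is
defined. The closed form $d^ch$ pulls back to zero on the normalization of each component of
$F$, so it has no periods on $N$. Hence $h$ is the real part of a non--constant holomorphic
function $t$ on $N$ which vanishes on $F$. Write $\operatorname{div}(t)=F^*+R$, where $F^*$
has the same support as $F$, and $R$ is effective and has no component in common with $F$. Then
\[ 0=\operatorname{div}(t)\cdot F=F^*\cdot F+R\cdot F=R\cdot F,\]
so $R$ is disjoint from $F$. Thus the support of $F$ is a compact connected component of
$t^{-1}(0)$, and $t$ restricts to a proper map from a neighborhood of $F$ onto a disk. The
components of its smooth fibers are uncountably many compact curves $\wt\Phi$ of square zero.

The images $\Phi=p(\wt\Phi)$ are complete algebraic curves contained in $V$. There are
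uncountably many of them, since $\G$ is countable. For any two of them, possibly equal, we have
\[ p_*\wt\Phi\cdot\Phi'=\wt\Phi\cdot p^*\Phi'=0,\]
because all components of $p^*\Phi'$ are compact. So these curves are nef and pairwise
disjoint. By Lemma \ref{lem:three} they lie in fibers of a morphism $f:X\to B$ with connected
fibers. One of them is therefore a smooth fiber $\Phi$. It has finite monodromy, since it is
covered by the compact curve $\wt\Phi$.

As $\Phi\subset V$, there is a dense Zariski open subset $B^\circ\subset B$ over which $f$ is
smooth and has all its fibers in $V$. The group $\pi_1(f^{-1}(B^\circ))$ surjects onto $\G$.
Hence $\G_\Phi$ is a finite normal subgroup of $\G$, and the infinite group $\G/\G_\Phi$ is a
quotient of $\pi_1(B^\circ)$. Let $A\subset V$ be a curve which does not lie in a fiber. A
dense open subset of $A^\nu$ maps dominantly to $B^\circ$, so the image of its fundamental
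group has finite index in $\pi_1(B^\circ)$. Thus $\G_A$ is infinite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rational}}

We apply Proposition \ref{prop:dich} with $V=X$ and the universal cover $\wt X$. Rational curves
have trivial monodromy, so case (2) of the proposition gives case (2) of the theorem. In that
case either the general fiber is $\P^1$ and $X$ is birationally ruled, or all rational curves
lie in the finitely many singular fibers.

Now assume that the intersection form on compact divisors in $\wt X$ is negative definite. Let
$A_1,\dots,A_N$ be distinct rational curves in $X$, and let $\FF$ be the set of irreducible
components of their preimages. These components are compact, and $\G=\pi_1(X)$ permutes them
freely with $N$ orbits. By Lemma \ref{lem:pf} the matrix $M=(F\cdot F')$ is injective on
$\ell^2(\FF)$.

For $F\in\FF$ choose a compactly supported Chern form $\theta_F$ of $\OO(F)$ in such a way that
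the family $(\theta_F)$ is $\G$--equivariant. The supports have bounded overlap. So
$r\mapsto\theta_r=\sum r(F)\theta_F$ is a bounded equivariant map from $\ell^2(\FF)$ to the
closed $L^2$--forms of type $(1,1)$. Suppose that the harmonic projection of $\theta_r$
vanishes. Then $\theta_r$ is an $L^2$--limit of differentials of compactly supported forms,
and therefore
\[ (Mr)(F)=\int\theta_r\wedge\theta_F=0\qquad\mbox{for all }F\in\FF.\]
Hence $r=0$. Denote by $h^{p,q}_{(2)}$ the $\G$--dimension of the space of harmonic
$L^2$--forms of type $(p,q)$ on $\wt X$. We have shown that $N\leq h^{1,1}_{(2)}$.

By Gromov's theorem \cite{Gr89,ABR92}, if the universal cover of a compact K\"ahler manifold
has non--zero first $L^2$--Betti number, then it admits a proper holomorphic map onto the disk.
A general fiber of such a map would be a compact curve of square zero. So in our case the
$L^2$--Betti numbers vanish in degree one, and by duality in degree three. They vanish in
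degrees zero and four because $\G$ is infinite. Atiyah's $L^2$--index theorem \cite{At76} now
gives
\[ \chi(\OO_X)=h^{0,2}_{(2)},\qquad c_2(X)=2h^{0,2}_{(2)}+h^{1,1}_{(2)}.\]
By Noether's formula $h^{1,1}_{(2)}=10\chi(\OO_X)-K_X^2$. This proves Theorem
\ref{thm:rational}.

\subsection{Proof of Theorem \ref{thm:main}}\label{section:main}

The two cases exclude each other, since $b_2^{(2)}(U,\a)$ is finite. We assume that (2) fails.
Let $A_1,\dots,A_N$ be distinct curves with finite monodromy and put
$U'=U\sm\bigcup A_i$. We have to show that
\begin{equation}\label{eq:goal}
\sum_{i=1}^N\frac1{|\G_{A_i}|}\leq b_2^{(2)}(U,\a).
\end{equation}
The group $\pi_1(A_i^\circ)$ surjects onto $\pi_1(A_i^\nu)$, so \eqref{eq:gysin} becomes an exact
sequence of $\ng$--modules
\[ H^1(U';\ng)\xrightarrow{\ \mathrm{res}\ }\bigoplus_{i=1}^N\ng^{\G_{A_i}}
\longrightarrow H^2(U;\ng).\]
Thus \eqref{eq:goal} follows once we know that the residue map is zero. As
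$\ng\subset\ell^2(\G)$, it suffices to show that every crossed homomorphism
$\b:\pi_1(U')\to\ell^2(\G)$ vanishes on the meridians of the $A_i$.

We first remove the finite ramification at infinity. Choose a smooth projective
compactification $X_0$ of $U'$ which dominates the projective closure of $U$ and whose boundary
$\sum D_j$ has simple normal crossings. The strict transforms of the $A_i$ are among the $D_j$.
Let $n_j$ be the order of the image in $\G$ of a meridian of $D_j$ if this order is finite,
and let $n_j=1$ otherwise. By Kawamata's covering lemma \cite[Proposition~4.1.12]{La04} there
is a finite morphism $q:X\to X_0$ from a smooth projective surface such that
$q^*D_j=n_jD_j'$ and $D'=\sum D_j'$ is a reduced divisor with simple normal crossings.

Put $W=X\sm D'=q^{-1}(U')$, and denote by $\a'$ and $\b'$ the pull--backs of $\a$ and $\b$ to
$\pi_1(W)$. The image $\G'$ of $\a'$ has finite index in $\G$, so it is infinite. Every meridian
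of $D'$ is sent by $\a'$ either to the identity or to an element of infinite order. Let $V$ be
obtained from $X$ by removing the components of the second kind. Then $\a'$ factors through
$\pi_1(V)$ and defines a connected Galois cover $p:\wt V\to V$ with group $\G'$.

We claim that case (1) of Proposition \ref{prop:dich} holds for this cover. Otherwise we have a
fibration $f:X\to B$ as in case (2). The images of its general fibers give uncountably many
curves in $U$. They have finite monodromy, because a dominant morphism of smooth curves has an
image of finite index on fundamental groups. Conversely, let $A\neq A_1,\dots,A_N$ be a curve in
$U$ with finite monodromy. A curve in $V$ which dominates $A$ has finite monodromy, so it lies in
a fiber of $f$. This bounds the degree of $A$. Thus case (2) of Theorem \ref{thm:main} holds,
contrary to our assumption. This proves the claim.

Let $E$ be an irreducible component of $D'\cap V$ with meridian $\mu_E$. We have
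$\a'(\mu_E)=1$, and by \eqref{eq:gysin} the residue $b_E=\b'(\mu_E)\in\ell^2(\G)$ is invariant
under $\G'_E$. So $b_E=0$ if $\G'_E$ is infinite. If $\G_E'$ is finite, then $E$ is complete.
Indeed, if the closure of $E$ met a removed component, then a small loop in $E$ around the
intersection point would be freely homotopic in $V$ to a meridian of that component, and its
image in $\G'$ would have infinite order. Hence the components of $p^{-1}(E)$ are compact
whenever $b_E\neq0$.

Fix $x\in\G$. The restriction of $\b'$ to $\ker\a'=\pi_1(p^{-1}(W))$ is a homomorphism.
Evaluating its values at $x$ gives a class $c\in H^1(p^{-1}(W);\C)$. The components $F$ of
$p^{-1}(E)$ correspond to the cosets $g\G_E'$ in $\G'$. The component corresponding to
$g=\a'(\gamma)$ has meridian $\gamma\mu_E\gamma^{-1}$, and
$\b'(\gamma\mu_E\gamma^{-1})=gb_E$. So the residue of $c$ along this component is
\[ r(F)=b_E(g^{-1}x).\]
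Let $\FF$ be the set of compact irreducible components of $p^{-1}(D'\cap V)$. The formula shows
that $r$ is supported on $\FF$ and belongs to $\ell^2(\FF)$.

By \eqref{eq:gysin} the class of $\sum r(F)F$ in $H^2(\wt V;\C)$ is zero. Evaluating it on the
curves in $\FF$, we get $Mr=0$, where $M=(F\cdot F')$. This is an intersection matrix for the
action of $\G'$, and by the claim it is negative definite on finitely supported vectors. Lemma
\ref{lem:pf} gives $r=0$. As $x$ was arbitrary, $b_E=0$ for every $E$.

Finally, $n_j=1$ when $D_j$ is the strict transform of $A_i$. A meridian of a component of
$D_j'$ then maps to a meridian of $A_i$. So $\b$ vanishes on the meridians of the $A_i$, which
completes the proof of Theorem \ref{thm:main}.

\subsection{Proof of Corollary \ref{cor}}

For (1), suppose that there are infinitely many such curves. They have trivial monodromy for
$\a=\mathrm{id}$, so by Theorem \ref{thm:main} their degrees are bounded. Hence infinitely many
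of them form a Zariski dense set of members of an irreducible algebraic family of curves. Over
a dense open subset of the base, the genus and the number of punctures of the normalization are
constant. So $U$ is dominated by a family of curves with normalization $\P^1$ or $\C$. This forces
the logarithmic Kodaira dimension to be $-\infty$.

For (2), Theorem \ref{thm:rational} allows us to assume that the variety $Z$ has dimension at
least three. Suppose that $D_1,D_2,\dots$ are distinct rationally connected prime divisors. The
fundamental group of a resolution surjects onto that of the normalization, so the
normalizations of the $D_i$ are simply connected. Let $S\subset Z$ be a very general complete
intersection surface. Then $\pi_1(S)=\pi_1(Z)$, and the $D_i\cap S$ are distinct, reduced and
irreducible curves which meet the smooth locus of $D_i$. Their normalizations map to the
normalizations of the $D_i$, so they have trivial monodromy. By Theorem \ref{thm:main} their
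degrees are bounded, and so are the degrees of the $D_i$.

Thus infinitely many $D_i$ form a Zariski dense set of members of an irreducible family. After
shrinking the base, this family has a simultaneous resolution. Rational connectedness is
invariant under smooth projective deformations \cite[Theorem~IV.3.11]{Ko96}. So the general
member is rationally connected and $Z$ is uniruled, a contradiction.

\subsection{Proof of Theorem \ref{thm:charp}}

Let $X$ be the surface. Choose a tower of connected Galois \'etale covers $X_i\to X$ with
groups $G_i$ whose orders tend to infinity. We regard $G=\varprojlim G_i$ as a discrete group.
For each rational curve $A\subset X$ choose compatible lifts of its normalization
$\P^1\to X$, and denote their images by $A_i\subset X_i$. The preimage of $A$ in $X_i$ is the
union of the $|G_i|$ distinct curves $gA_i$.

Consider two distinct branches through a point of $X$, lying on rational curves $A$ and $A'$.
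There is a unique $g\in G$ such that their lifts to $A_i$ and to $gA_i'$ pass through a common
point for all $i$. For $(A',g)\neq(A,1)$ let $m_{AA'}(g)$ be the sum of the local intersection
numbers of the pairs of branches which give $g$. Define $m_{AA}(1)$ by
$\sum_gm_{AA}(g)=A^2$. Then
\begin{equation}\label{eq:push}
A_i\cdot\bar gA_i'=\sum_{g\mapsto\bar g}m_{AA'}(g)\qquad\mbox{for all }\bar g\in G_i.
\end{equation}
This is clear when the two curves are distinct, and the remaining case follows from the
projection formula.

Given a finite set $\scra$ of rational curves, let $M$ be the intersection matrix on
$\FF=\scra\times G$ with entries $m_{AA'}(g^{-1}g')$. A finitely supported integral vector $F$
defines a divisor $F_i$ on $X_i$, and $F_i^2=\langle MF,F\rangle$ for large $i$ by
\eqref{eq:push}. The number of $\bar g\in G_i$ for which $F_i$ meets $\bar gF_i$ is bounded
independently of $i$. So for large $i$ the divisor $F_i$ has three pairwise disjoint
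translates. The Hodge index theorem on $X_i$ shows that $F_i^2\leq0$. Hence $M$ is negative
semi--definite on finitely supported vectors, for every $\scra$.

Suppose that $M$ is not definite for some $\scra$. By \eqref{eq:abs} there is a non--zero,
non--negative integral vector $F$ with finite support and square zero. It lies in the kernel of
the matrix of every finite set containing $\scra$. By \eqref{eq:push} the effective divisor
$F_i$ is therefore orthogonal to all lifts of all rational curves in $X$. In particular it is
nef. For large $i$, Lemma \ref{lem:three} gives a fibration of $X_i$ whose fibers contain all
these lifts. If there were infinitely many rational curves, then the geometric generic fiber
would have a rational component, and $X$ would be uniruled. So in this case we are done.

We can now assume that $M$ is negative definite for every $\scra$. By Lemma \ref{lem:pf} it is
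injective on $\ell^2(\FF)$. Let $M_i$ be the intersection matrix of the lifts to $X_i$ of the
curves in $\scra$. The norms of the $M_i$ are uniformly bounded. By \eqref{eq:push}, for each
$k\geq0$ and all large $i$ we have
\[ \frac{\operatorname{tr}M_i^k}{|G_i|}=\sum_{A\in\scra}
\langle M^k\delta_{(A,1)},\delta_{(A,1)}\rangle.\]
As in \cite{Lu94}, the normalized spectral measures of the $M_i$ converge weakly to the
spectral measure of $M$. The latter has no atom at zero, so $\dim\ker M_i=o(|G_i|)$. It follows
that
\[ |\scra|\cdot|G_i|-o(|G_i|)=\operatorname{rank}M_i\leq b_2(X_i),\]
where we use $\ell$--adic Betti numbers.

Let $\gamma$ be the genus of a smooth hyperplane section of $X$. Its preimage in $X_i$ is
connected and ample, so $b_1(X_i)\leq2+|G_i|(2\gamma-2)$. Therefore
\[ b_2(X_i)=|G_i|\,c_2(X)-2+2b_1(X_i)\leq|G_i|\,(c_2(X)+4\gamma-4)+2.\]
Letting $i\to\infty$ we get $|\scra|\leq c_2(X)+4\gamma-4$. This bound does not depend on
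$\scra$, and Theorem \ref{thm:charp} follows.

\begin{remark}
\begin{enumerate}
\item We have proved only the part of Lang's conjecture which concerns rational curves, and only
when the fundamental group is infinite. An elliptic curve with infinite monodromy carries no
square summable flat section, so Theorem \ref{thm:main} does not count it. We do not know
whether there can be infinitely many such curves on a surface of general type with infinite
fundamental group.
\item If $\G$ has finite subgroups of unbounded order, then Theorem \ref{thm:main} allows
infinitely many curves with finite monodromy in case (1), provided that the orders $|\G_A|$ grow
fast enough. We do not know whether this occurs.
\item It is natural to ask whether, in dimension $n$, the $L^2$--Betti numbers bound in the same
way the number of isolated subvarieties of dimension at least $n/2$ with finite monodromy. In
codimension greater than one, distinct subvarieties can have negative intersection numbers, and
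Lemma \ref{lem:pf} no longer applies.
\end{enumerate}
\end{remark}

\end{document}
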